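\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\mathsf w}
\newcommand{\vv}{\mathbf v}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability for indefinite strings]{Sharp stability in the inverse spectral problem for indefinite strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eckhardt and Kostenko proved that a generalized indefinite string
\[
-u''=z\,u\,\omega+z^2u\,\upsilon
\]
is determined by its Weyl--Titchmarsh function. We find the exact asymptotic modulus of continuity of this inverse problem, with no a priori assumption on the coefficients. If the Weyl--Titchmarsh function is known up to an error $\varepsilon$ on a disc, then the largest possible error in the integrated coefficients at depth $s$ is $(\pi+o(1))\,s/\log\log(1/\varepsilon)$. The same holds for de Branges' theorem on canonical systems. We also obtain the sharp estimate for spectral measures known on a bounded interval, and we show that for Krein strings the optimal rate is $(\log(1/\varepsilon))^{-1/2}$.
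\end{abstract}

\maketitle

\section{Introduction}

By a theorem of M.\ G.\ Krein \cite{KK}, a vibrating string with a non-negative mass distribution is determined by its Weyl--Titchmarsh function. J.\ Eckhardt and A.\ Kostenko \cite{EK} removed the sign restriction. They considered the equation
\begin{equation}
-u''=z\,u\,\omega+z^2u\,\upsilon
\end{equation}
on $[0,L)$, with a real distribution $\omega\in H^{-1}_{\rm loc}[0,L)$ and a non-negative Borel measure $\upsilon$. We call the triple $(L,\omega,\upsilon)$ a \emph{string}. Their main result \cite[Theorem~6.1]{EK} says that passing to the Weyl--Titchmarsh function $m$ is a bijection from strings onto Herglotz--Nevanlinna functions.

A string is encoded by a plane curve $\gamma$, namely the graph of the second anti-derivative of $\omega$ with a parametrization that records $\upsilon$. Locally uniform convergence of these curves is equivalent to that of the Weyl--Titchmarsh functions; see \cite[Proposition~6.2]{EK} and its proof, and Y.\ Kasahara \cite{Kas} for Krein strings. These statements carry no rate, which leaves two questions. \emph{How far apart can two strings be if their Weyl--Titchmarsh functions differ by at most $\varepsilon$ on a disc? How far apart can they be if their spectral measures agree on a long interval?}

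Estimates of this kind are known for more regular operators under a priori bounds. For Sturm--Liouville operators they include the work of V.\ A.\ Marchenko and K.\ V.\ Maslov \cite{MM} and the later papers \cite{Hr,MW,SS}. R.\ V.\ Bessonov and P.\ V.\ Gubkin \cite{BG} treat Dirac operators with square integrable potentials, and \cite{Th} treats finite-dimensional families of canonical systems near the free one. For general canonical systems, the size of $m$ at high energies is well understood \cite{EKT,LPW}, and the spectral data of several classes of strings have been characterized \cite{EK3}. In the general inverse problem, however, uniqueness rests on L.\ de Branges' ordering theorem \cite{dB}, and continuity is then deduced by compactness. As pointed out in \cite[Sections~1.4 and~2.1]{BG}, no explicit estimate for this homeomorphism was known.

This article answers both questions with sharp constants. Fix a compact set $K$ with non-empty interior in the open upper half-plane $\C_+$, and for two strings put
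\begin{equation}
\rho=\max_K|f_1-f_2|,\qquad f_j=\frac{m_j-i}{m_j+i},\qquad d_s=|\gamma_1(s)-\gamma_2(s)|.
\end{equation}
Our main result, Theorem~\ref{thmMain}, shows that for every $s>0$
\begin{equation}\label{eqMain}
\sup\{d_s\,|\,\rho\le\varepsilon\}=\frac{(\pi+o(1))\,s}{\log\log(1/\varepsilon)},\qquad\varepsilon\to0,
\end{equation}
where the supremum runs over all pairs of strings. For spectral data that agree on $(-R,R)$, the largest error is $(\pi/2+o(1))\,s/\log R$ (Theorem~\ref{thmWindow}). The second logarithm in \eqref{eqMain} is a feature of indefinite strings. It is already present when $\upsilon=0$ and $\omega$ consists of finitely many signed point masses, whereas for Krein strings the supremum is of exact order $(\log(1/\varepsilon))^{-1/2}$ (Theorem~\ref{thmKrein}).

The proof of the upper bound in \eqref{eqMain} does not use the ordering theorem. In particular, it gives an independent proof of the injectivity in \cite[Theorem~6.1]{EK} and of de Branges' uniqueness theorem for canonical systems.

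After the preliminaries, Section~\ref{secBasic} derives the inequality behind all our upper bounds. It starts from the mixed product of regular and Weyl solutions that C.\ Bennewitz \cite{Be} used for the local Borg--Marchenko theorem. No high energy asymptotics are available here, and we study instead the sign changes of the argument of an associated quotient. Section~\ref{secLoc} shows that the inequality applies to approximate and to partial spectral data. The extremal examples are built in Section~\ref{secEx}, the main theorems are proved in Section~\ref{secMain}, and Section~\ref{secKrein} deals with Krein strings. Appendix~\ref{app} contains the notation and standard facts on canonical systems that are used throughout.

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants, which are absolute unless stated otherwise. Given a string, let $\w\in L^2_{\rm loc}[0,L)$ be the normalized anti-derivative of $\omega$, so that $\omega(g)=-\int\w g'$ for test functions $g$. Set
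\[
\varsigma(x)=x+\int_0^x\w(t)^2dt+\upsilon([0,x)),\qquad \xi(s)=\sup\{x\in[0,L)\,|\,\varsigma(x)\le s\}.
\]
The curve of the string is $\gamma(s)=\bigl(\xi(s),\int_0^{\xi(s)}\w\bigr)$. The change of variables in the proof of \cite[Theorem~6.1]{EK} identifies strings with Hamiltonians $H$. It preserves the Weyl--Titchmarsh function and gives
\begin{equation}\label{eqM}
M(s):=\int_0^sH(t)\,dt=\begin{pmatrix}s-\xi(s)&\int_0^{\xi(s)}\w\\[2pt] \int_0^{\xi(s)}\w&\xi(s)\end{pmatrix}.
\end{equation}
We use both descriptions freely. For two strings and two points $s_1,s_2\ge0$, the quantity that we estimate is
\begin{equation}
a=\sqrt{\max\{0,-\det D\}},\qquad D=M_1(s_1)-M_2(s_2).
\end{equation}
If $s_1=s_2=s$, then $D$ has trace zero and $a=\|D\|=d_s$. If $s_j=\varsigma_j(x)$ with $x<\min\{L_1,L_2\}$, then $D_{22}=0$ and $a=|\int_0^x(\w_1-\w_2)|$.

\begin{lemma}\label{lemTwo}
There is a $c_K>0$ such that $\rho\le e^{-N}$ with $N\geq0$ implies
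\[
|f_1(z)-f_2(z)|\le2\exp\Bigl(-\frac{c_KN\im z}{(1+|z|)^2}\Bigr),\qquad z\in\C_+.
\]
\end{lemma}

\begin{proof}
The set $K$ contains a disc $\{|B|\le q\}$, where $B(z)=(z-z_0)/(z-\bar z_0)$. Outside this disc, the three circles theorem gives $\log(|f_1-f_2|/2)\le-N\log|B|/\log q$. Now use $-2\log|B|\ge1-|B|^2=4\im z\,\im z_0/|z-\bar z_0|^2$.
\end{proof}

For a function $X$ on the upper semicircle of radius $r$, we write
\[
b_r(X)=\frac2{\pi r}\int_0^\pi\im X(re^{i\theta})\sin\theta\,d\theta .
\]
Let $U$ be the fundamental matrix of a Hamiltonian, fix $s\ge0$, and put
\[
E(z)=\tfrac12\vv^*U(z,s)\vv,\qquad \vv=(1,i)^\top .
\]

\begin{lemma}\label{lemH}
We have $1\le|E|\le\|U(\,\cdot\,,s)\|$ on $\overline{\C_+}$. The branch $h=\log E$ with $h(0)=0$ has the following properties.
\begin{enumerate}
\item[(i)] Let $u\in\R^2$ and $A(z)=u^\top U(z,s)(0,1)^\top$. If $A(0)\ne0$, then $A$ has no zeros in $\C_+$ and $|\im(\log(A/A(0))-h)|\le2\pi$ there.
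\item[(ii)] If $\|U(z,s)\|\le\exp(\beta|z|^\alpha)$ for all $z$, where $\alpha\in\{\frac12,1\}$, then
\[
\int_0^\pi|h(re^{i\theta})|\,d\theta\le C\beta r^\alpha .
\]
\item[(iii)] $\int_0^\infty|b_r(h)|\,dr/r\le\pi s/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form in \eqref{eqForm} satisfies $4[F]=|\vv^*F|^2-|\vv^\top F|^2$. Since $[U\vv]\ge[\vv]=1$ on $\overline{\C_+}$, the first claim follows.

(i) For $|p|,|q|<1$, the vector $F=U(\vv+q\bar\vv)$ has $[F]\ge1-|q|^2>0$, and so $(\vv^*+p\vv^\top)F\neq0$. This expression is affine in each of $p$ and $q$ and equals $2E$ at $p=q=0$. The argument of a zero-free affine function on a disc differs by less than $\pi/2$ from its value at the centre. Hence $(\vv^*+p\vv^\top)F/E$ omits $(-\infty,0]$. As $p$ and $q$ tend to suitable points of the unit circle, this function tends to a non-zero multiple of $A/E$. By Hurwitz's theorem, $A/E$ has no zeros in $\C_+$, and its argument varies by at most $2\pi$.

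(ii) As $\re h\ge0$, the Schwarz--Pick lemma gives $|h'(z)|\le\re h(z)/\im z\le\beta|z|^\alpha/\im z$. Integrating from $0$ to $ir$ and then along the circle, we obtain the bound $|h(re^{i\theta})|\le\beta r^\alpha(2+|\log\tan(\theta/2)|)$.

(iii) By \eqref{eqU}, we have $ih(z)=sz/2+O(z^2)$. Thus $ih(-1/z)$ is a Herglotz--Nevanlinna function that behaves like $-s/(2z)$ at infinity. Consequently,
\[
ih(z)=\int_\R\frac{z\,d\nu(t)}{1-tz}
\]
for a non-negative measure $\nu$ of total mass $s/2$. It follows that $b_r(h)=\int k(tr)\,d\nu(t)$, where
\[
k(\tau)=-\frac2\pi\int_0^\pi\re\frac{e^{i\theta}}{1-\tau e^{i\theta}}\,\sin\theta\,d\theta .
\]
The function $k$ is odd, and expansion into geometric series gives
\[
\frac\pi4k(\tau)=\sum_{j\ge1}\frac{\tau^{2j-1}}{4j^2-1}\quad(0<\tau<1),\qquad
\frac\pi4k(\tau)=\frac1\tau-\sum_{j\ge1}\frac{\tau^{-2j-1}}{4j^2-1}\quad(\tau>1).
\]
Both expressions are positive. The claim therefore follows from
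\[
\int_0^\infty|k(\tau)|\frac{d\tau}\tau=\frac4\pi\Bigl(1+2\sum_{j\ge1}\frac1{(4j^2-1)^2}\Bigr)=\frac\pi2 .\qedhere
\]
\end{proof}

\section{The basic inequality}\label{secBasic}

Fix two Hamiltonians and points $s_1,s_2$. Let $h_j$ be the function from Lemma~\ref{lemH} for $U_j(\,\cdot\,,s_j)$, and from now on write $h=h_1-h_2$.

Suppose that $a>0$. The matrix $JD$ has trace zero and determinant $-a^2$, so its eigenvalues are $\pm a$. Let $u$ be a real unit vector with $u^\top JD=\pm a u^\top$, and define real entire functions by
\[
\bigl(B_j(z),A_j(z)\bigr)=u^\top U_j(z,s_j).
\]
By \eqref{eqU}, both rows equal $u^\top$ at zero, and their difference is $\mp az\,u^\top+O(z^2)$. If $A_j(0)\ne0$, we thus have
\begin{equation}\label{eqZero}
A_1/A_2=1\mp az+O(z^2),\qquad A_2B_1-A_1B_2=O(z^2).
\end{equation}

\begin{proposition}\label{propBasic}
Let $n_1,n_2$ be real meromorphic functions on the disc $|z|<2R$, and put $\psi_j=n_jA_j-B_j$ and $G_j=A_j\psi_j$. Assume that
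\begin{enumerate}
\item[(a)] $n_1-n_2$ is analytic in the disc and is $O(z^2)$ at zero;
\item[(b)] $n_j$ is analytic at zero and $G_j(0)\ne0$ for $j=1,2$;
\item[(c)] $\im G_j>0$ in the upper half of the disc for $j=1,2$.
\end{enumerate}
Then
\begin{equation}\label{eqBasic}
a\le|b_r(h)|+\frac Cr+\frac{Cr}{R^2}\int_0^\pi|h(Re^{i\theta})|\,d\theta,\qquad0<r\le R.
\end{equation}
\end{proposition}

\begin{proof}
Set $W=A_1\psi_2/(A_2\psi_1)$. On the upper half of the disc, define
\[
\eta=\log\frac{G_1}{G_2},\qquad \zeta=\log W=2\log\frac{A_1}{A_2}-\eta,
\]
with the branches that vanish at zero. These functions continue analytically to $(-2R,2R)$, apart from a discrete set of logarithmic singularities, and they are real near zero. By (a) and \eqref{eqZero}, the function
\[
\Delta=A_1\psi_2-A_2\psi_1=(n_2-n_1)A_1A_2+A_2B_1-A_1B_2
\]
is analytic in the whole disc and is $O(z^2)$ at zero. Hence
\begin{equation}\label{eqDer}
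\zeta(z)=O(z^2),\qquad|\eta'(0)|=2a.
\end{equation}
By (c) we have $|\im\eta|\le\pi$. On the real axis $\im(\zeta+\eta)\in2\pi\Z$, and therefore
\begin{equation}\label{eqDom}
|\im\eta(x)|\le|\im\zeta(x)|.
\end{equation}
Finally, Lemma~\ref{lemH}(i) shows that in the upper half of the disc
\begin{equation}\label{eqClose}
|\im(\zeta-2h)|\le9\pi .
\end{equation}

\emph{Step 1: Between two real points at which $\im\zeta$ has opposite signs, there is a point $t\ne0$ with $\zeta(t)=0$.}
On the real axis, $\im\zeta$ is a step function with values in $\pi\Z$. It jumps by $\pm k\pi$ at a zero or pole of $W$ of order $k$. The identity
\begin{equation}\label{eqId}
G_1G_2\,(W-1)^2=\Delta^2\,W
\end{equation}
shows that $G_1G_2$ vanishes to order at least $k$ at such a point. By (c), real zeros of $G_j$ are simple and have positive derivative, so that $k\le2$. If $k=2$, then both $G_1$ and $G_2$ vanish. In this case $W=(A_1/A_2)^2G_2/G_1$ is positive on both sides of the point, and $\im\zeta\in2\pi\Z$ there. Thus no single jump leads from one strict sign to the other.

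Between the two given points there is consequently an interval on which $\zeta$ is real and whose endpoints are zeros or poles of $W$. Let $G$ be the square root of $G_1G_2$ that has positive imaginary part in the upper half of the disc. By \eqref{eqId} we have $2G\sinh(\zeta/2)=\pm\Delta$. Hence $G$ continues meromorphically across the interval and is real on it. It is strictly increasing between its poles and tends to zero at both endpoints, so it has a pole $t$ in the interval. Since $\Delta$ is analytic, $\zeta(t)=0$. By (b), $t\ne0$.

\emph{Step 2: One of the two signs of $\im\zeta$ is rare.}
For each sign change of $\im\zeta$ in $(-R,R)$, choose one point $t_l$ as in Step~1. Form the finite Blaschke product
\[
p(z)=\pm\prod_l\frac{R(z-t_l)}{R^2-t_lz},
\]
with the sign chosen so that $p\im\zeta\ge0$ on $(-R,R)$. On the closed upper half-disc of radius $R$, the function $\zeta/(z^2p)$ has only logarithmic singularities. Let $\Gamma$ be the semicircle from $R$ to $-R$. The real function $1/p$ is analytic and bounded for $|z|\ge R$, so $\im\int_\Gamma dz/(z^2p)=0$. Since $|p|=1$ on $\Gamma$, Cauchy's theorem gives, for every real $\alpha$,
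\[
\int_{-R}^R\frac{|\im\zeta(x)|}{x^2|p(x)|}\,dx=-\im\int_\Gamma\frac{\zeta(z)-\alpha}{z^2p(z)}\,dz\le\frac{I}{R},\qquad I=\int_0^\pi|\zeta(Re^{i\theta})-\alpha|\,d\theta .
\]
By \eqref{eqClose}, we have $|(\zeta-2h)'(z)|\le C/\im z$ on $\Gamma$. With $\alpha=\re(\zeta-2h)(iR)$, integration along $\Gamma$ yields
\begin{equation}\label{eqI}
I\le C+2\int_0^\pi|h(Re^{i\theta})|\,d\theta .
\end{equation}
Choose $\sigma\in\{\pm1\}$ with $\sigma p(0)\le0$. By the Schwarz lemma, $|p(x)-p(0)|\le2|x|/R$. Wherever $\sigma\im\zeta(x)>0$, we therefore have $0<\sigma p(x)\le2|x|/R$. It follows that
\begin{equation}\label{eqRare}
\int_{-r}^r\frac{(\sigma\im\zeta(x))^+}{x^2}\,dx\le\frac{2rI}{R^2}.
\end{equation}

\emph{Step 3: Conclusion.}
For $X=\eta$ and $X=\zeta$, integrate $X(z)(z^{-2}-r^{-2})$ around the upper half-disc of radius $r$, indented at zero. Taking imaginary parts gives Carleman's formula
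\[
X'(0)=\frac1\pi\int_{-r}^r\im X(x)\Bigl(\frac1{x^2}-\frac1{r^2}\Bigr)dx+b_r(X).
\]
Apply it to $\eta$ and use \eqref{eqDer} and \eqref{eqDom}. Then write $|\im\zeta|=2(\sigma\im\zeta)^+-\sigma\im\zeta$, and use \eqref{eqRare} and the formula for $\zeta$. This gives
\[
2a\le\frac1\pi\int_{-r}^r|\im\zeta(x)|\Bigl(\frac1{x^2}-\frac1{r^2}\Bigr)dx+\frac4r\le\sigma b_r(\zeta)+\frac{4rI}{\pi R^2}+\frac4r .
\]
The claim now follows from \eqref{eqClose} and \eqref{eqI}.
\end{proof}

Averaging over the radius eliminates $h$.

\begin{corollary}\label{corAv}
Suppose that \eqref{eqBasic} holds, that $S\ge s_1+s_2$ and that $\ell=\log(SR)\ge2$. Then
\[
a\le\frac{\pi S}{4\ell}\Bigl(1+C\frac{\log\ell}{\ell}\Bigr).
\]
\end{corollary}

\begin{proof}
By \eqref{eqU} and Lemma~\ref{lemH}(ii), the last term in \eqref{eqBasic} is at most $CSr/R$. Integrate \eqref{eqBasic} over $[\ell/S,R/\ell]$ with respect to $dr/r$. Lemma~\ref{lemH}(iii) then gives $a(\ell-2\log\ell)\le\pi S/4+CS/\ell$.
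\end{proof}

\section{Localization in the spectral parameter}\label{secLoc}

We now establish \eqref{eqBasic} in two situations. In the first one, $m_1$ and $m_2$ are merely close, and they need not have any singularities in common. We take $n_1=n_2=m_1$, and the main task is to show that $G_2$ still has positive imaginary part all the way down to the real axis.

\begin{proposition}\label{propApprox}
There is an absolute constant $C_0$ with the following property. Let $R>0$ and $Q\ge1$, and suppose that
\begin{align*}
\|U_j(z,s_j)\|&\le e^Q &&\text{for }|z|\le8R,\ j=1,2,\\
|f_1(z)-f_2(z)|&\le e^{-C_0Q} &&\text{for }\im z=3R,\ |\re z|\le7R.
\end{align*}
Then \eqref{eqBasic} holds.
\end{proposition}

\begin{proof}
\emph{Reductions.}
We use the operations (T1)--(T4) of Appendix~\ref{app}. By scaling we may take $R=1$. We may also assume $a\ge1$, since otherwise \eqref{eqBasic} is trivial.

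Prolong both Hamiltonians as in (T3), replacing $s_j$ by $s_j+1$. Then apply a common rotation so that both unit left eigenvectors $u_\pm$ of $JD$ have non-zero second component. These steps change neither $a$ nor $h$, and they do not increase $|f_1-f_2|$. Afterwards we have $|f_j(i)|\le1/e$ and
\begin{equation}\label{eqRed}
|m_j(i)|<3,\qquad[\Phi_j(i,s_j)]\ge\tfrac12\sinh1,\qquad\|U_j(z,s_j)\|\le e^{5Q}\quad(|z|\le8).
\end{equation}
Next, truncate both Hamiltonians far beyond $s_1$ and $s_2$ as in (T4), with a vector $g$ that is parallel to none of $u_\pm$ and $(1,0)^\top$. This preserves $a$, $h$ and \eqref{eqRed}, and $|f_1-f_2|\le2e^{-C_0Q}$ holds on the segment. Now the functions $m_j$ are meromorphic, with $m_j(0)=g_1/g_2$. For $n_1=n_2=m_1$ and either choice $u=u_\pm$, conditions (a) and (b) of Proposition~\ref{propBasic} are satisfied. Condition (c) holds for $G_1$ by \eqref{eqG} and \eqref{eqRed}, because $\psi_1\not\equiv0$. It remains to verify (c) for $G_2$.

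\emph{Choice of the eigenvector.}
Cauchy's estimate gives $\|D\|\le e^{5Q}$. Choose the signs of $u_\pm$ so that they form an angle $\vartheta\le\pi/2$. From $(u_+-u_-)^\top JD=a(u_++u_-)^\top$ we get $\tan(\vartheta/2)\ge e^{-5Q}$. Moreover, $|\Psi_2(i,s_2)|\ge e^{-5Q}$, since $\|U_2^{-1}\|=\|U_2\|$. Hence $|u^\top\Psi_2(i,s_2)|\ge ce^{-10Q}$ for one of the choices $u=u_\pm$, which we now fix. By \eqref{eqG}, the function $G=A_2(m_2A_2-B_2)$ is a meromorphic Herglotz--Nevanlinna function with
\begin{equation}\label{eqLow}
\im G(i)\ge ce^{-20Q}.
\end{equation}
The function $G_2$ differs from $G$ by $(m_1-m_2)A_2^2$. Its poles are among those of $m_1$, so they are real and simple and have negative residues.

\emph{Positivity.}
By the integral representation of $m_j$ and \eqref{eqRed}, the area integral of $|m_j|$ over $|z|\le8$ is at most $C$. So there is an $x_0\in[6,7]$ such that the integral of $|m_1|+|m_2|$ over the vertical sides of the rectangle $\Gamma$ with corners $\pm x_0\pm3i$ is at most $C$. On the horizontal sides we have $|m_j|\le C$, and hence $|m_1-m_2|\le Ce^{-C_0Q}$.

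Fix $z\in\C_+$ with $|z|<2$. For $\kappa\ge1$, set $\chi(t)=\exp(-\kappa(t-z)(t-\bar z))$. If $X$ is one of $G$ and $G_2$, with poles $t_k$ and residues $-c_k<0$, then
\[
\mathcal I(X):=\frac1{2\pi i}\oint_\Gamma\frac{X(t)\chi(t)\,dt}{(t-z)(t-\bar z)}=\frac{\im X(z)}{\im z}-\sum_{|t_k|<x_0}\frac{c_k\chi(t_k)}{|t_k-z|^2}.
\]
In particular, $\im G_2(z)/\im z\ge\mathcal I(G_2)$. For $X=G$, the first term on the right equals $\beta+\sum_kc_k|t_k-z|^{-2}$ with a constant $\beta\ge0$. Since $(1-e^{-\kappa y})/y\ge1/(1+y)$ for $y>0$, we obtain
\[
\mathcal I(G)\ge\beta+\sum_k\frac{c_k}{1+|t_k-z|^2}\ge\frac19\im G(i).
\]
We have $|\chi|\le e^{-7\kappa}$ on the vertical sides of $\Gamma$ and $|\chi|\le e^{9\kappa}$ on the horizontal ones. Therefore
\[
|\mathcal I(G_2)-\mathcal I(G)|\le Ce^{10Q}\bigl(e^{-7\kappa}+e^{9\kappa-C_0Q}\bigr).
\]
Take $\kappa$ to be a large absolute multiple of $Q$, and then take $C_0$ large. In view of \eqref{eqLow}, this gives $\mathcal I(G_2)>0$, so that Proposition~\ref{propBasic} applies.
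\end{proof}

We say that two strings have \emph{the same spectral data on $(-R,R)$} if $m_1-m_2$ continues analytically to $|z|<R$ and is $O(z^2)$ at zero. By the integral representation in \cite[Section~5]{EK}, the first condition means that the lengths are equal and that the spectral measures agree on $(-R,R)$. The second condition is a normalization. Indeed, point masses of $\omega$ and $\upsilon$ at the origin add a linear polynomial to $m$, so the spectral measure does not detect them, and the condition can always be met by adding such masses.

\begin{proposition}\label{propWindow}
If two strings have the same spectral data on $(-2R,2R)$, then \eqref{eqBasic} holds.
\end{proposition}

\begin{proof}
We may assume $a>0$. The measures in the integral representations of $m_1$ and $m_2$ have a common restriction $\mu$ to $(-2R,2R)$. In both functions, replace $\int(\lambda-z)^{-1}d\mu$ by $\int(\lambda-z)^{-1}d\mu^k$, where the measures $\mu^k$ have finite support in $(-2R,2R)\setminus\{0\}$ and converge weakly to $\mu$. Call the new functions $m_j^k$. By including in $\mu^k$ an atom of mass $\sqrt{\tau_k}$ at a sufficiently small $\tau_k\in(0,1/k)$, we arrange that $m_j^k(0)\to\infty$.

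We have $m_1^k-m_2^k=m_1-m_2$, and $m_j^k\to m_j$ locally uniformly on $\C_+$. By Theorem~\ref{thmdB}, the corresponding quantities $U_j^k$, $D^k$, $a^k$ and $h^k$ converge. One of the unit left eigenvectors of $JD$ has non-zero second component, and it is a limit of such eigenvectors of $JD^k$. With these vectors and $n_j=m_j^k$, conditions (a) and (b) hold for large $k$. Condition (c) follows from \eqref{eqG}, because $G_j$ has a pole at $\tau_k$ and so is not constant. It remains to apply Proposition~\ref{propBasic} and let $k\to\infty$.
\end{proof}

\section{Strings with finite spectrum}\label{secEx}

All measures in this section have finite support in $\R\setminus\{0\}$. For such a real measure $\mu$, we write
\begin{equation}\label{eqmmu}
m_\mu(z)=\int\Bigl(\frac1{\lambda-z}-\frac1\lambda\Bigr)d\mu(\lambda),\qquad\|\mu\|_*=\int\frac{d|\mu|(\lambda)}{\lambda^2}.
\end{equation}
The first lemma expresses $\int\w$ through the positions of the atoms. It shows that even atoms of very small mass can have a visible effect.

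\begin{lemma}\label{lemPoly}
Let $\mu\ge0$, and let $P$ be a polynomial with $P(0)=1$ whose zeros are simple and are atoms of $\mu$. Set
\[
x_*=\sum_{P(\lambda)=0}\frac1{\mu(\{\lambda\})\lambda^2P'(\lambda)^2},\qquad\tau^2=\int\frac{P(\lambda)^2}{\lambda^2}\,d\mu(\lambda).
\]
The string with Weyl--Titchmarsh function $m_\mu$ satisfies $s-\xi(s)\le\|\mu\|_*$ for all $s$, and
\[
\Bigl|\int_0^x\w(t)\,dt-P'(0)\Bigr|\le\tau\sqrt x,\qquad x>x_* .
\]
\end{lemma}

\begin{proof}
In the notation of Lemma~\ref{lemKac}, the matrix $M(s)$ equals $\sum_k\vartheta_kg_kg_k^\top$ plus a non-negative multiple of $\operatorname{diag}(0,1)$. Here $\vartheta_k\in[0,1]$ is the proportion of the $k$-th interval that lies in $[0,s]$. Bessel's inequality gives $M_{11}(s)\le\|\mu\|_*$, which is the first claim. In particular, $L=\infty$.

Now take $s=\varsigma(x)$, so that $M_{22}(s)=x$. By Lagrange interpolation at the zeros of $P$, every polynomial $q$ of degree less than $\deg P$ satisfies $|q(0)|^2\le x_*\int|q|^2d\mu$. Hence $\sum_{k<\deg P}p_k(0)^2\le x_*<x$, and so $\vartheta_k=1$ for $k<\deg P$. Write $1/\lambda=q(\lambda)+P(\lambda)/\lambda$, where $\deg q<\deg P$ and $q(0)=-P'(0)$. Then
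\[
M_{12}(s)=-\sum_k\vartheta_kp_k(0)\int\frac{p_k}{\lambda}\,d\mu=P'(0)-\sum_k\vartheta_kp_k(0)\int\frac{p_kP}\lambda\,d\mu .
\]
By the Cauchy--Schwarz and Bessel inequalities, the last sum has modulus at most $\tau\sqrt x$.
\end{proof}

The second lemma imitates the contribution of distant atoms to $m_\mu$ by atoms that are closer to the origin.

\begin{lemma}\label{lemCheb}
Let $l\in\{1,2\}$, $X\ge2$ and $N\in\mathbb N$, and let $\nu\ge0$ be supported in $[2X,\infty)$. Put
\[
\kappa=4NX^2\exp\bigl(2NX^{-l/2}\bigr)\|\nu\|_* .
\]
There is a real measure $\tilde\nu$ on $[-X,X]$, supported in $(0,X]$ if $l=1$, such that $\|\tilde\nu\|_*\le\kappa$ and $|m_\nu(z)-m_{\tilde\nu}(z)|\le\kappa e^{-N}$ for $|z|\le1/3$.
\end{lemma}

\begin{proof}
In the variable $y=1/z$, we have $m_\nu=\int(y-1/\lambda)^{-1}\lambda^{-2}d\nu$. Let $\mathsf T_N$ be the Chebyshev polynomial of degree $N$, and set $p(y)=\mathsf T_N(1+2X^{-l}-2y^l)$. The $lN$ zeros of $p$ are real and simple, and they are positive if $l=1$. At each of them, $|y|>1/X$ and $|p'(y)|\ge1/X$. Moreover, $|p(y)|\le\exp(2NX^{-l/2})$ on $[0,1/X]$, and $|p(y)|\ge2^{N-1}3^N\geq e^N$ for complex $|y|\ge3$. Partial fractions give
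\[
\frac1{p(y)}\int\frac{p(1/\lambda)}{y-1/\lambda}\,\frac{d\nu(\lambda)}{\lambda^2}=m_\nu(z)-m_{\tilde\nu}(z),
\]
where $\tilde\nu$ is supported on the reciprocals of the zeros of $p$. At each zero of $p$ we have $|y-1/\lambda|\ge1/(2X)$, so the residue of the left-hand side has modulus at most $\kappa/(2N)$. Both estimates follow.
\end{proof}

\begin{proposition}\label{propEx}
Fix $\delta\in(0,1/2)$ and put $s(n)=2(1+2\delta)\log n$. For every sufficiently large even $n$, each of the following conditions is met by a pair of strings with $d_{s(n)}\ge\pi-5\delta$:
\begin{enumerate}
\item[(i)] the strings have the same spectral data on $(-n/\log n,n/\log n)$;
\item[(ii)] $|m_1(z)-m_2(z)|\le\exp(-n^{2-\delta})$ for $|z|\le1/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\delta$. Write
\[
V(z)=\prod_{k=1}^n\Bigl(1+\frac{iz}k\Bigr)=V_1(z)+iV_2(z)
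\]
with real polynomials $V_1$ and $V_2$. On the real axis, $V=|V|e^{i\varphi}$ with $\varphi(x)=\sum_k\arctan(x/k)$. The even polynomial $V_1=|V|\cos\varphi$ has $n$ simple real zeros. They form a symmetric set $\Lambda$, on which $|V_1'|=|V|\varphi'$. Since $\deg V_2<n$,
\[
\frac{V_2(z)}{V_1(z)}=\sum_{\lambda\in\Lambda}\frac1{\varphi'(\lambda)(\lambda-z)}.
\]
We differentiate this at zero, and we also evaluate it at $i$, where $V$ vanishes. This gives
\begin{equation}\label{eqSums}
\sum_{\lambda\in\Lambda}\frac1{\varphi'(\lambda)\lambda^2}=\sum_{k=1}^n\frac1k,\qquad\sum_{\lambda\in\Lambda}\frac1{\varphi'(\lambda)(1+\lambda^2)}=1 .
\end{equation}

Let $T=n/\log n$. On $[T,2T]$ we have $\varphi'\ge\frac12\sum_{2T\le k\le n}1/k$, which tends to infinity with $n$. Hence there is a set $\Lambda_0\subset\Lambda\cap[T,2T]$ with
\[
\frac\pi2-2\delta\le\beta:=\sum_{\lambda\in\Lambda_0}\frac1\lambda\le\frac\pi2-\delta .
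\]
It has at most $\pi T$ elements. Define
\[
P(z)=\frac{V_1(z)}{\prod_{\lambda\in\Lambda_0}(1-z/\lambda)},\qquad g(x)=\frac{\prod_{\lambda\in\Lambda_0}(1+|x|/\lambda)}{|V(x)|},
\]
so that $P(0)=1$ and $P'(0)=\beta$. The product formula for $\sinh$ shows that
\[
\frac{e^{\pi|x|-x^2/n}}{1+2\pi|x|}\le|V(x)|^2\le e^{\pi|x|}.
\]
Consequently, $g(x)\le Ce^{-\delta|x|/2}$ for $|x|\le\delta n/2$. For $x\ge\delta n/2$, the function $g$ decreases, because there
\[
\frac{xg'(x)}{g(x)}\le\pi T-\sum_{k=1}^n\frac{x^2}{k^2+x^2}<0 .
\]
Thus $g\le C$ on $\R$. Since also $g(x)\le e^{\pi|x|/2}$, we get $g(x)\le1+\delta+Cx^2/(1+x^2)$.

Let $\mu_0$ be the symmetric measure with mass $g(\lambda)/\varphi'(\lambda)$ at each $\lambda\in\Lambda$, and let $\nu$ be its restriction to $\Lambda_0$. By \eqref{eqSums},
\[
\|\mu_0\|_*\le(1+\delta)\log n+C,\qquad\|\nu\|_*\le Ce^{-\delta T/2}.
\]
At each zero $\lambda$ of $P$, we have $|P'(\lambda)|\ge1/\mu_0(\{\lambda\})$. Therefore $x_*\le\|\mu_0\|_*$ in Lemma~\ref{lemPoly} whenever $\mu\ge\mu_0-\nu$. For suitable such $\mu$, we take
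\[
m_1(z)=m_\mu(z),\qquad m_2(z)=-m_\mu(-z).
\]
Symmetric parts of $\mu$ do not contribute to $m_1-m_2$. By (T5), $d_s=2|\int_0^{\xi_1(s)}\w_1|$.

For (i), let $\mu=\mu_0-\nu$. Then $m_1(z)-m_2(z)=-m_\nu(z)-m_\nu(-z)$ is analytic for $|z|<T$, is even, and vanishes at zero. In this case $\tau=0$.

For (ii), apply Lemma~\ref{lemCheb} with $l=2$, $X=\delta T/30$ and $N=\lfloor X^2\rfloor$. Here $\kappa\le CX^4e^{-13X}$. Let $\mu$ be the sum of $\mu_0-\nu+\tilde\nu$, the measure $|\tilde\nu|$, and the reflection of $|\tilde\nu|$ in the origin. Then $|m_1-m_2|\le2\kappa e^{-N}\le\exp(-n^{2-\delta})$ for $|z|\le1/3$. Since $|P(x)|\le e^{3\pi|x|/2}$ for $|x|\le T/2$, we have $\tau^2\le3\kappa e^{3\pi X}\le Ce^{-X}$.

In both cases, $\xi_1(s(n))\ge s(n)-\|\mu\|_*>x_*$ for large $n$. Lemma~\ref{lemPoly} now gives $d_{s(n)}\ge2\beta-2\tau\sqrt{s(n)}\ge\pi-5\delta$.
\end{proof}

\section{Stability of the inverse spectral problem}\label{secMain}

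We can now prove the main result.

\begin{theorem}\label{thmMain}
There is a constant $C$, depending only on $K$, with the following property. Let $S>0$ and $N\ge C\max\{S,1/S\}$. If two strings satisfy $\rho\le e^{-N}$, then
\begin{equation}\label{eqUpper}
a\le\frac{\pi S}{2\log(SN)}\Bigl(1+C\,\frac{\log\log(SN)}{\log(SN)}\Bigr)
\end{equation}
whenever $s_1+s_2\le S$. In particular, the right-hand side bounds $d_s$ for $2s\le S$, and it bounds $|\int_0^x(\w_1-\w_2)|$ for $\varsigma_1(x)+\varsigma_2(x)\le S$. The constant $\pi$ is optimal: for every $s>0$,
\begin{equation}\label{eqLimit}
\lim_{\varepsilon\to0}\ \log\log(1/\varepsilon)\,\sup\{d_s\,|\,\rho\le\varepsilon\}=\pi s .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Upper bound.}
Put $R=c\sqrt{N/S}$ and $Q=8SR$, where the small constant $c$ depends on $K$. Once $c$ is fixed, the assumption on $N$ with a large $C$ ensures that $R\ge1$ and $SR\ge e^2$. The first hypothesis of Proposition~\ref{propApprox} holds by \eqref{eqU}. On the segment in the second hypothesis, Lemma~\ref{lemTwo} gives
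\[
|f_1-f_2|\le2\exp\Bigl(-\frac{c_KN}{27R}\Bigr)=2\exp\Bigl(-\frac{c_KQ}{216c^2}\Bigr)\le e^{-C_0Q},
\]
provided that $c$ is small enough. Corollary~\ref{corAv} with $\ell=\frac12\log(SN)+\log c$ yields \eqref{eqUpper}. Taking $S=2s$, we see that the upper limit in \eqref{eqLimit} is at most $\pi s$.

\emph{Lower bound.}
Rescale the pair from Proposition~\ref{propEx}(ii) by (T1) with the factor $s(n)/s$. For large $n$, the rescaled disc $|z|\le s(n)/(3s)$ contains $K$. Since $|f_1-f_2|\le2|m_1-m_2|$, the new pair satisfies
\begin{equation}\label{eqScaled}
d_s\ge\frac{(\pi-5\delta)s}{2(1+2\delta)\log n}
\end{equation}
and $\rho\le2\exp(-n^{2-\delta})$. The least even $n$ with $2\exp(-n^{2-\delta})\le\varepsilon$ satisfies $(2-\delta)\log n\sim\log\log(1/\varepsilon)$. Let $\varepsilon\to0$ and then $\delta\to0$.
\end{proof}

\begin{remark}
The limit \eqref{eqLimit} does not change if one admits only strings for which $\upsilon=0$ and $\omega$ is a finite sum of signed point masses. Indeed, the Hamiltonians in the lower bound consist of finitely many constant pieces of rank one. A common rotation preserves $\rho$ and $d_s$, and it can be chosen so that no piece equals $\operatorname{diag}(1,0)$. By \eqref{eqM}, the resulting strings have $\upsilon=0$, and $\w$ is a step function.
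\end{remark}

The second question of the introduction has a similar answer.

\begin{theorem}\label{thmWindow}
If two strings have the same spectral data on $(-R,R)$ and $SR\ge20$, then
\[
a\le\frac{\pi S}{4\log(SR)}\Bigl(1+C\,\frac{\log\log(SR)}{\log(SR)}\Bigr)
\]
whenever $s_1+s_2\le S$. For every $s>0$, the supremum of $d_s$ over all such pairs is asymptotic to $\pi s/(2\log R)$ as $R\to\infty$.
\end{theorem}

\begin{proof}
The estimate follows from Proposition~\ref{propWindow} and Corollary~\ref{corAv}, with $R/2$ in place of $R$. For the lower bound, rescale the pair from Proposition~\ref{propEx}(i) with the factor $s(n)/s$. The new pair satisfies \eqref{eqScaled} and has the same spectral data on $(-2n/s,2n/s)$. Choose the least even $n\ge sR/2$, and let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Krein strings}\label{secKrein}

A string is a \emph{Krein string} if $\upsilon=0$ and $\omega$ is a non-negative measure. By \cite[Proposition~7.3]{EK}, this happens exactly when $m$ is a Stieltjes function, that is, when $m(z)=\alpha+\int_{[0,\infty)}(\lambda-z)^{-1}d\mu(\lambda)$ with $\alpha\ge0$ and $\mu\ge0$. In this class the inverse problem is exponentially more stable. We determine the order of the modulus of continuity, though not its asymptotic constant.

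\begin{theorem}\label{thmKrein}
For every $s>0$ there are $c,C>0$, depending on $s$ and $K$, such that for all small $\varepsilon$
\[
\frac c{\sqrt{\log(1/\varepsilon)}}\le\sup\{d_s\,|\,\rho\le\varepsilon\}\le\frac C{\sqrt{\log(1/\varepsilon)}},
\]
where the supremum runs over all pairs of Krein strings.
\end{theorem}

\begin{proof}
\emph{Upper bound.}
We first check a uniform version of the classical growth estimate,
\begin{equation}\label{eqHalf}
\|U(z,s)\|\le\exp\bigl((s+3)|z|^{1/2}\bigr),
\end{equation}
using weighted norms in the manner of \cite{Ro}. For $|z|\le1$ it follows from \eqref{eqU}, so let $k=|z|^{1/2}\ge1$. Since $\w$ is non-negative and non-decreasing, we have $H=gg^\top$ with a unit vector $g(t)$ that turns monotonically through an angle of at most $\pi/2$. By approximation, we may assume that $g$ is a step function. Consider the norm $k|g^\top F|+|g^\top JF|$ of a solution $F$. Across a step of length $t$, it grows by a factor of at most $1+kt$. When $g$ turns through an angle $\vartheta$, it grows by a factor of at most $1+k\vartheta$. Hence $\|U(z,s)\|\le2k\exp(ks+k\pi/2)$, which gives \eqref{eqHalf}.

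Let $N=\log(1/\varepsilon)$. The functions $y\mapsto y\,m_j(y^2)$ are Herglotz--Nevanlinna functions. For two points of $\overline{\C_+}$, the distance of their Cayley transforms is comparable to their chordal distance. Multiplication by $y$ changes the latter by a factor of at most $\max\{|y|,1/|y|\}$. We may therefore apply Lemma~\ref{lemTwo} to these functions, with $\sqrt K$ in place of $K$. For $R\ge1$, this gives
\[
|f_1(z)-f_2(z)|\le C\sqrt R\,\exp\bigl(-cN/\sqrt R\,\bigr),\qquad\im z=3R,\quad|\re z|\le7R .
\]
Thus Proposition~\ref{propApprox} applies with $Q=(s+3)\sqrt{8R}$ when $R$ is a sufficiently small fixed multiple of $N$. Take $r=R$ in \eqref{eqBasic}. By \eqref{eqHalf} and Lemma~\ref{lemH}(ii), we get $d_s\le CR^{-1/2}\le CN^{-1/2}$.

\emph{Lower bound.}
Let $\lambda_k=(k-\frac12)^2$, and let $n$ be large. For $j=1,2$, put
\[
P_j(z)=\prod_{k\le jn}\Bigl(1-\frac z{\lambda_k}\Bigr),\qquad\mu_j^0=\sum_{k\le jn}e^{-\lambda_k/(2n)}\delta_{\lambda_k}.
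\]
The full product over all $k$ equals $\cos(\pi\sqrt z)$, and $\sum_{k>2n}1/\lambda_k\ge1/(4n)$. Hence $|P_j'(\lambda)|\ge\frac\pi2\lambda^{-1/2}e^{\lambda/(4n)}$ at every zero $\lambda$ of $P_j$. For $P_j$ and any measure that dominates $\mu_j^0$, we therefore have $x_*\le4\pi^{-2}\sum_k1/\lambda_k=2$ in Lemma~\ref{lemPoly}.

The measure $\nu=\mu_2^0-\mu_1^0$ is supported in $[n^2,\infty)$, and $\|\nu\|_*\le e^{-n/2}$. Apply Lemma~\ref{lemCheb} with $l=1$, $X=(n/20)^2$ and degree $\lfloor X\rfloor$, so that $\kappa\le4X^3e^{-2n/5}$. With the positive and negative parts of $\tilde\nu$, set
\[
\mu_1=\mu_1^0+\tilde\nu_+,\qquad\mu_2=\mu_2^0+\tilde\nu_-,\qquad m_j=5+m_{\mu_j}.
\]
Then $|m_1-m_2|\le e^{-cn^2}$ for $|z|\le1/3$. On $[0,X]$ we have $|P_j|\le\cosh(\pi\sqrt X)\le e^{\pi n/20}$, and so $\tau^2\le\kappa e^{\pi n/10}\le e^{-cn}$ for both measures.

Since $\int\lambda^{-1}d\mu_j\le\pi^2/2+X\kappa\le5$, each $m_j$ is a Stieltjes function. Adding a constant to $m$ adds the same constant to $\w$. By Lemma~\ref{lemKac}, the non-decreasing function $\w_j$ eventually equals $5$, so $0\le\w_j\le5$ and $\varsigma_j(x)\le26x$. Fix $s_0>52$ so large that $K$ lies in the disc $|z|\le s_0/(3s)$. Then $2<\xi_j(s_0)\le s_0$, and Lemma~\ref{lemPoly} gives
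\[
\int_0^{\xi_j(s_0)}\w_j(t)\,dt-5\xi_j(s_0)=P_j'(0)+O(e^{-cn}).
\]
As $P_1'(0)-P_2'(0)\ge1/(4n)$, it follows that $d_{s_0}\ge c/n$. Scaling by (T1) with the factor $s_0/s$ preserves Stieltjes functions and produces a pair with $d_s\ge c/n$ and $\rho\le2e^{-cn^2}$. It remains to take $n$ of order $\sqrt{\log(1/\varepsilon)}$.
\end{proof}

\appendix

\section{Canonical systems}\label{app}

We follow the conventions of \cite[Appendix~A]{EK}; for proofs of the standard facts below, see \cite{Re}. A \emph{Hamiltonian} is a measurable function $H$ on $[0,\infty)$ whose values are real non-negative definite $2\times2$ matrices of trace one, and which is not almost everywhere equal to $\operatorname{diag}(1,0)$. Its fundamental matrix and its Weyl--Titchmarsh function are defined by
\[
JU'=zHU,\quad U(z,0)=\mathrm{Id},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad m(z)=\lim_{s\to\infty}\frac{U_{11}(z,s)}{U_{12}(z,s)}.
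\]
The matrix $U(\,\cdot\,,s)$ is real entire, has determinant one, and satisfies
\begin{equation}\label{eqU}
\|U(z,s)\|\le e^{s|z|},\qquad U(z,s)=\mathrm{Id}-zJM(s)+O(z^2).
\end{equation}
For every solution of $JF'=zHF$, we have
\begin{equation}\label{eqForm}
[F]'=(\im z)\,F^*HF,\qquad\text{where }[F]=\im(\bar F_1F_2).
\end{equation}
For $z\in\C_+$, the Weyl discs $\{y\,|\,[U(z,s)(1,-y)^\top]\le0\}$ decrease to the point $m(z)$ as $s\to\infty$.

Put $\Phi=U(0,1)^\top$ and $\Psi=U(1,-m)^\top$. Then $\det(\Psi,\Phi)=1$, and $[\Phi]\ge0\ge[\Psi]$ for $z\in\C_+$. For a real unit vector $u$, the function $G=-(u^\top\Phi)(u^\top\Psi)$ thus satisfies
\begin{equation}\label{eqG}
\im G=|u^\top\Psi|^2[\Phi]-|u^\top\Phi|^2[\Psi]\ge|u^\top\Psi|^2[\Phi]\ge0,\qquad z\in\C_+ .
\end{equation}

The following operations are verified by direct computation. As before, we write $f=(m-i)/(m+i)$.
\begin{enumerate}
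\item[(T1)] \emph{Scaling.} For $k>0$, the Hamiltonian $H(ks)$ has the data $U(z/k,ks)$, $M(ks)/k$ and $m(z/k)$.
\item[(T2)] \emph{Rotation.} For a rotation $O$, passing to $O^\top HO$ conjugates $U$ and $M$ by $O$, preserves $E$, and multiplies $f$ by a unimodular constant that depends only on $O$.
\item[(T3)] \emph{Prolongation.} Put a unit interval with $H=\frac12\mathrm{Id}$ in front of $H$. The new data at $s+1$ are $U(z,s)e^{-zJ/2}$, $M(s)+\frac12\mathrm{Id}$ and $e^{-iz/2}E(z)$, and $f$ becomes $e^{iz}f$.
\item[(T4)] \emph{Truncation.} Replace $H$ on $[t,\infty)$ by $gg^\top$, where $g$ is a real unit vector with $g_2\ne0$. The new Weyl--Titchmarsh function is the first entry of $g^\top U(z,t)$ divided by the second. Its values lie in the Weyl discs at $t$, so it converges to $m$ locally uniformly on $\C_+$ as $t\to\infty$.
\item[(T5)] \emph{Reflection.} Changing the sign of the off-diagonal entries of $H$, that is, of $\omega$, turns $m(z)$ into $-m(-z)$.
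\end{enumerate}

Next we state de Branges' theorem \cite{dB} together with its continuity properties; see \cite[Chapter~5]{Re}. It is not used in the proof of \eqref{eqUpper}.

\begin{theorem}\label{thmdB}
Each Herglotz--Nevanlinna function is the Weyl--Titchmarsh function of exactly one Hamiltonian, up to null sets. If $m^k\to m$ locally uniformly on $\C_+$, then for every $s$ we have $M^k(s)\to M(s)$, and $U^k(\,\cdot\,,s)\to U(\,\cdot\,,s)$ locally uniformly on $\C$.
\end{theorem}

The last lemma is the finite case of the Hamburger Hamiltonians of I.\ S.\ Kac \cite{Kac}; see \cite{EK2} for the corresponding strings. We verify it in our normalization.

\begin{lemma}\label{lemKac}
Let $\mu\ge0$ consist of $n$ atoms in $\R\setminus\{0\}$, and let $p_0,\dots,p_{n-1}$ be its orthonormal polynomials. Put $g_k=(-\int\lambda^{-1}p_k\,d\mu,\ p_k(0))^\top$. The Hamiltonian that equals $g_kg_k^\top/|g_k|^2$ on consecutive intervals of length $|g_k|^2$, and $\operatorname{diag}(0,1)$ afterwards, has the Weyl--Titchmarsh function $m_\mu$ from \eqref{eqmmu}.
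\end{lemma}

\begin{proof}
Let $F$ be the solution that starts at $(1,-m_\mu(z))^\top$. Across the $k$-th interval, $g_k^\top F$ is constant and $F$ changes by $-z(g_k^\top F)Jg_k$. Orthogonality gives
\[
g_k^\top Jg_j=-\int\frac{p_k(\lambda)-p_k(0)}{\lambda}\,p_j(\lambda)\,d\mu(\lambda),\qquad j<k .
\]
By induction, $g_k^\top F=\int(z-\lambda)^{-1}p_k\,d\mu$ on the $k$-th interval. At the end of the last bounded interval, Parseval's identity therefore gives
\[
F_2=-m_\mu(z)-z\int\frac{d\mu(\lambda)}{\lambda(z-\lambda)}=0 .
\]
From there on, $F$ is constant with $[F]=0$. Hence $m_\mu(z)$ lies in every Weyl disc.
\end{proof}

\end{document}
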